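\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\sO}{{\mathcal O}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sL}{{\mathcal L}}
\newcommand{\sR}{{\mathcal R}}
\newcommand{\sV}{{\mathcal V}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\F}{{\mathbb F}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Chow group, klt singularities and rational points]{Cohen--Macaulay klt varieties over $\F_q$ with trivial Chow group of 0-cycles have $1$ modulo $q$ points}
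\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $X$ be a normal, projective, geometrically connected variety of dimension $n$ over a perfect field $k$ of characteristic $p>0$. We write $H^i(X)$ for its rigid cohomology and $H^i(X)_{<1}$ for the part with slopes in $[0,1[$. Consider the condition
\begin{equation}\label{chow}
CH_0\big(X\times_k\overline{k(X)}\big)\otimes\Q=\Q .
\end{equation}
By Bloch's argument \cite{Bl}, it provides a smooth dense open $U\subset X$ and a $0$-cycle $\xi$ such that a multiple of the graph of $U\to X$ is rationally equivalent to $\xi\times U$ on $X\times U$. These cycles have classes \cite{Pe} in the dual of $H^{2n}_c(X\times U)$, which is $\bigoplus_i\Hom(H^i(X),H^i(U))$. Comparing them, one finds that
\begin{equation}\label{dies}
H^i(X)\to H^i(U)\ \text{ is zero for } i>0 .
\end{equation}
As noted in \cite{BE}, this does not require $X$ to be smooth. When $X$ is smooth, the kernel in \eqref{dies} has slopes $\ge1$, and one obtains Esnault's theorem \cite{Es} that $H^i(X)_{<1}=0$ for $i>0$.

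Esnault asked for a singular version. Some restriction is needed, by an example of Koll\'ar \cite{BEL}, and Blickle and Esnault \cite{BE} showed that Witt-rational singularities are enough. Klt singularities are expected to be Witt-rational. This was proved with the minimal model program in dimension $3$ \cite{GNT,HW3}, and in dimension $4$ for $p>5$ assuming resolution of singularities \cite{HW4}. In arbitrary dimension, Baudin \cite{Ba} proved the slope $0$ part of the statement for $F$-rational singularities, and raised the pseudo-rational and klt cases.

This note treats Cohen--Macaulay klt singularities in every dimension and characteristic, without resolution of singularities. A pair $(X,\Delta)$ has $\Delta\ge0$ and $K_X+\Delta$ $\Q$-Cartier. It is klt, resp.\ lc, if all divisors over $X$ have log discrepancy $>0$, resp.\ $\ge0$. We say that $X$ is of klt type at $x$ if some neighbourhood of $x$ underlies a klt pair.

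\begin{thm}\label{thm:chow}
Assume \eqref{chow}, and let $i>0$. If $X$ satisfies Serre's condition $S_{i+1}$ and is of klt type at every point of codimension $\le i$, then $H^i(X)_{<1}=0$.
\end{thm}

Over $k=\F_q$, the number $|X(k)|$ is the alternating sum of the traces of Frobenius on the $H^i(X)$ \cite{ELS}. Hence:

\begin{cor}\label{cor:point}
Let $X$ over $\F_q$ be Cohen--Macaulay and of klt type at every point. If \eqref{chow} holds, then $|X(\F_q)|\equiv1$ modulo $q$.
\end{cor}

Section \ref{sec:comments} shows that klt cannot be replaced by lc here. To apply the theorem to singular Fano varieties one has to verify \eqref{chow}. In characteristic $0$ this follows from \cite{Zh,HM,Fu}. In characteristic $p$ it is known for smooth Fano varieties \cite[V.2.13]{Ko}, for threefolds of Fano type with $p>5$ \cite{GNT}, and for globally $F$-regular varieties \cite{JLR}. We prove:

\begin{thm}\label{thm:fano}
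Let $(X,\Delta)$ be a pair with $-(K_X+\Delta)$ ample which is lc outside a finite set. Then \eqref{chow} holds.
\end{thm}

For such a pair $H^n(X,\sO_X)$ vanishes, being dual to $H^0(X,\omega_X)$. So $H^n(X)_{<1}=0$ by \cite{BBE}, and Theorem \ref{thm:chow} is only needed for $i<n$.

\begin{cor}\label{cor:fano}
Let $(X,\Delta)$ be a pair with $-(K_X+\Delta)$ ample which is klt outside a finite set, and let $X$ be Cohen--Macaulay. Then $H^i(X)_{<1}=0$ for all $i>0$. If $k=\F_q$, then $|X(\F_q)|\equiv1$ modulo $q$.
\end{cor}

This applies to all Gorenstein canonical Fano varieties, and to Fano varieties with arbitrary isolated Cohen--Macaulay singularities. We do not know how to remove the Cohen--Macaulay hypothesis.

Both theorems rest on Lemma \ref{lem:cartier}, which uses the Cartier operator to produce valuations of small log discrepancy. For non-divisorial valuations, log discrepancy means Temkin's K\"ahler seminorm \cite{Te}; Canton \cite{Ca} related log discrepancies to Cartier maps in another way. The maximality argument in that lemma is Bergman's \cite{Bg}. Theorem \ref{thm:chow} then follows from a maximum principle on a skeleton, inspired by the negativity lemma and by the weight functions of \cite{MN}. For Theorem \ref{thm:fano} we extract a non-lc place from Harder--Narasimhan filtrations, as is done in K-stability \cite{XZ}. We also adapt the foliation argument of Miyaoka, using an observation of Jovinelly, Lehmann and Riedl \cite{JLR}.

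\section{Proof of Theorem \ref{thm:chow}}

In view of \eqref{dies}, it is enough to prove the following.

\begin{thm}\label{thm:inj}
If $X$ satisfies $S_{i+1}$ and is of klt type at every point of codimension $\le i$, then $H^i(X)_{<1}\to H^i(U)$ is injective for every dense open $U\subset X$.
\end{thm}

\subsection{Two lemmas on valuations}
In this subsection $F$ is a finitely generated field of transcendence degree $n$ over $k$. Valuations are real and trivial on $k$, unless stated otherwise. A \emph{coordinate system} is a tuple $y\in F^n$ with $dy=dy_1\wedge\dots\wedge dy_n\ne0$. Put $\dlog y=dy/y_1\cdots y_n$ and $D_j=y_j\,\partial/\partial y_j$. For $0\ne\omega\in(\Omega^n_{F/k})^{\otimes r}$ and a valuation $w$, define
\[
A_\omega(w,y)=\frac1r\,w\Big(\frac{\omega}{(\dlog y)^r}\Big),\qquad A_\omega(w)=\sup_yA_\omega(w,y).
\]
For $\epsilon\ge0$, consider the condition
\begin{equation}\label{der}
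w(D_jf)\ge w(f)-\epsilon\quad\text{for all $j$ and all $f\in F$}.
\end{equation}
It holds if $A_\omega(w)\le A_\omega(w,y)+\epsilon$, as one sees by replacing $y_j$ with $f$. Conversely, expanding a Jacobian determinant shows that it implies $A_\omega(w)\le A_\omega(w,y)+n\epsilon$.

In particular $A_\omega(w)=A_\omega(w,y)$ if $w$ is monomial in local coordinates $y$ on a smooth model. Let $(X,\Delta)$ be a pair with function field $F$, and let $\omega$ generate $\sO(r(K_X+\Delta))$ at the centre of $w$. Then $A_{X,\Delta}(w):=A_\omega(w)$ is the usual log discrepancy when $w$ is divisorial. The definition also gives, for a valuation $\nu$ of $F(t_1,\dots,t_m)$,
\begin{equation}\label{restr}
A_{\omega\wedge(\dlog t)^r}(\nu)\ge A_\omega(\nu|_F).
\end{equation}
The analogous inequality holds for an extension of the perfect ground field.

\begin{lem}\label{lem:approx}
{\rm(i)} Let $k\subset K\subset F$ be a subfield and $B\subset F$ a finitely generated $K$-algebra. If $w\ge0$ on $B$ and $A_\omega(w)<0$, then some divisorial valuation has the same two properties.

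{\rm(ii)} If $w$ is discrete and nontrivial, and $A_\omega(w)=A_\omega(w,y)$ for some $y$, then $w$ is divisorial.
\end{lem}

\begin{proof}
Suppose that \eqref{der} holds. For a power $q$ of $p$, write $f=\sum y^If_I^q$ with $I\in[0,q-1]^n$. When $q=p$, each term is obtained from $f$ by a polynomial over $\F_p$ of degree $\le n(p-1)$ in the $D_j$. By induction,
\begin{equation}\label{orth}
w(y^If_I^q)\ge w(f)-n(q-1)\epsilon .
\end{equation}
In case (ii) we may take $\epsilon=0$, so the $y^I$ form an orthogonal basis of $F$ over $F^p$. This extension has ramification index $p$, hence residue degree $p^{n-1}$. So the residue field of $w$ has transcendence degree $n-1$, and (ii) follows.

For (i), take a rational $\epsilon>0$ such that $\delta=2np\epsilon$ satisfies $A_\omega(w)+n\delta<0$, and take $y$ satisfying \eqref{der}. Let $\tau:F\to F[[T_1,\dots,T_n]]$ be the Taylor homomorphism, with $\tau(y_j)=y_j(1+T_j)$. For a valuation $v$ of $F$, let $v_\delta$ be the Gauss valuation on convergent series in which each $T_j$ has weight $\delta$. Say that a series is \emph{dominated} by one of its terms if all other terms have larger value.

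Apply \eqref{orth} with $q$ the least power of $p$ exceeding $|J|\ge1$. It shows that the coefficient of $T^J$ in $\tau(f)$ has value $\ge w(f)-\delta|J|/2$. So for $f\ne0$ the series $\tau(f)$ converges for $w_\delta$ and is dominated by its constant term $f$.

Write $F=k(y,z)$, with a separable equation $G(y,z)=0$. Choose finitely many polynomials $P\in k[y,Z]$ with $P(y,z)\neq0$. Include $\partial G/\partial Z$, and numerators and denominators of $\omega/(\dlog y)^r$ and of generators of $K$ and of $B$. Let $z_N$ be the truncation of $\tau(z)$ at order $N$, and let $T_0$ be a new variable of weight $c$. For $c$ large and then $N$ large:
\begin{itemize}
\item each $P(y(1+T),z_N+T_0)$ is dominated by $P(y,z)$;
\item $G(y(1+T),z_N+T_0)$ is dominated by $(\partial G/\partial Z)(y,z)\,T_0$.
\end{itemize}
These are finitely many strict inequalities. They therefore hold for every valuation $v$ close enough to $w$ on a certain finite subset of $F$.

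The values taken on a finite set by the valuations trivial on $K$ form a rational polyhedral fan \cite{BG}, whose nonzero rational points come from divisorial valuations. So we may take $v$ divisorial and $\Q$-valued, with $v\ge0$ on $B$ and $A_\omega(v,y)+n\delta<0$. By Hensel's lemma, $\tau(z)$ converges for $v_\delta$ and $v_\delta(\tau(z)-z_N)\ge c$. Thus each $\tau(P(y,z))$ is dominated by its constant term for $v_\delta$.

Put $w'=v_\delta\circ\tau$. The generators of $K$ have the same residues for $w'$ as for $v$, so $w'$ is trivial on $K$. The generators of $B$ and $\omega/(\dlog y)^r$ have the same values for both, so $w'\ge0$ on $B$. Since $\tau\circ D_j=(1+T_j)\,\partial/\partial T_j\circ\tau$, condition \eqref{der} holds for $w'$ with $\delta$ in place of $\epsilon$. Hence $A_\omega(w')<0$. Finally $\tau(F)$ lies in a finite extension of $F(T)$, on which $v_\delta$ is divisorial. So its nontrivial restriction $w'$ is divisorial.
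\end{proof}

Let $C$ be the Cartier operator on $\Omega^n_{F/k}$. For $q=p^e$, the map $C^e$ sends $\sum y^If_I^q\dlog y$ to $f_0\dlog y$, in any coordinate system.

\begin{lem}\label{lem:cartier}
Let $S\subset F$ be a $k$-subalgebra with fraction field $F$, and let $\eta$ be a nonzero $n$-form such that
\begin{equation}\label{stable}
\big(C^e(f\eta)\big)^r\in S\,\omega\quad\text{for all $f\in S$ and $e\ge0$}.
\end{equation}
Let $x\in F$, and suppose that $\nu_0(x)<0$ for some valuation $\nu_0\ge0$ on $S$. Then there is a valuation $\nu\ge0$ on $S$ such that $\nu(x)<0$ and $A_\omega(\nu)\le\gamma$ for every positive value $\gamma$ of $\nu$.
\end{lem}

\begin{proof}
Choose a finitely generated subalgebra $S_0\subset S$ with fraction field $F$. Choose $0\ne c\in S_0$ such that $S_0[1/c]$ is smooth, contains $x^{\pm1}$, and has $\eta$ and $\omega$ as generators of its canonical and $r$-canonical modules. Then $\nu_0(c)>0$. On $S'=S[1/c]$ put
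\[
\lambda_0(f)=\lim_N\frac1N\sup\{j\in\Z: f^N\in c^jS\}.
\]
We have $\lambda_0\le\nu_0/\nu_0(c)$, so $\lambda_0(1)=0$ and $\lambda_0(x)<0$.

Call $\lambda:S'\to\R\cup\{\infty\}$ \emph{admissible} if $\lambda\ge\lambda_0$, $\lambda(1)=0$,
\[
\lambda(f+g)\ge\min(\lambda(f),\lambda(g)),\quad \lambda(fg)\ge\lambda(f)+\lambda(g),\quad\lambda(f^N)=N\lambda(f),
\]
and if, for every coordinate system $y$ and every $g\in S'$ with $g\dlog y\in S'\eta$,
\begin{equation}\label{adm}
\lambda(g)>0\ \Longrightarrow\ \lambda\big((g\dlog y)^r/\omega\big)\ge0 .
\end{equation}
Every admissible $\lambda$ satisfies $\lambda(cf)=1+\lambda(f)$.

The function $\lambda_0$ is admissible. Indeed, if $\lambda_0(g)>0$, then for large $q=p^e$ the element $g^{q-1}$ lies in $c^jS$ with $j$ as large as we wish. So $g^q\dlog y\in S\eta$. As $C^e(g^q\dlog y)=g\dlog y$, \eqref{stable} gives \eqref{adm}.

Let $\lambda$ be admissible and let $\lambda(f)=\beta$ be finite. The increasing limit
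\[
\lambda_f(g)=\lim_N\big(\lambda(f^Ng)-N\beta\big)
\]
satisfies $\lambda_f\ge\lambda$ and $\lambda_f(fg)=\beta+\lambda_f(g)$. It is again admissible. Only \eqref{adm} needs an argument. Given $\delta>0$ and $\lambda_f(g)>0$, choose a large $N$ and an integer $j$ with $0\le N\beta-j<\delta$. Then $\lambda(f^Nc^{-j}g)>0$. Applying \eqref{adm} to this element gives $\lambda_f((g\dlog y)^r/\omega)>-r\delta$.

Suprema of chains of admissible functions are admissible. So there is a maximal admissible $\nu\ge(\lambda_0)_x$. Since $x$ is a unit in $S'$, we have $\nu(x)=\lambda_0(x)<0$. By maximality $\nu_f=\nu$ whenever $\nu(f)$ is finite, so $\nu$ is multiplicative.

Suppose that the prime ideal $\fp=\nu^{-1}(\infty)$ is nonzero. Then it meets $S_0[1/c]$ nontrivially. By smoothness there is a coordinate system $y$ in $S_0[1/c]$ with $y_1\in\fp$ and $(dy)^r/\omega\notin\fp$. But \eqref{adm}, applied to $g=c^{-j}y_1\cdots y_n$ for all $j$, gives $(dy)^r/\omega\in\fp$. Hence $\fp=0$, and $\nu$ extends to a valuation of $F$.

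Given $y$, choose $0\ne b\in S'$ with $b\dlog y\in S'\eta$. By \eqref{adm}, $A_\omega(\nu,y)\le\nu(g)$ for all $g\in bS'$ with $\nu(g)>0$. The semigroup $\nu(S'\setminus0)$ contains $\pm1$ and generates the value group. So it equals this group if the group is discrete, and is dense in $\R$ otherwise. The same then holds for $\nu(bS'\setminus 0)$, and the bound on $A_\omega(\nu)$ follows.
\end{proof}

\subsection{Residues}
In this subsection the ground field is algebraically closed. For a function field $F$ of transcendence degree $d$, let $H^j(F)$ be the colimit of the $H^j(U)$ over its smooth models. It vanishes for $j>d$. Rigid cohomology is a mixed Weil cohomology \cite{CD}, so these groups form a cycle module \cite{De,Ro}. In particular, a divisorial valuation $u$ has a residue map $\partial_u:H^j(F)\to H^{j-1}(\kappa(u))$, which lowers slopes by $1$. Pull-back to a finite extension is injective, and commutes with residues up to the ramification index.

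We use the theorem of Berthelot, Bloch and Esnault \cite[Theorem 1.1]{BBE}: if $\overline Z$ is proper and $Z$ is the complement of the subscheme defined by an ideal $I$, then
\begin{equation}\label{bbe}
H^j_c(Z)_{<1}=H^j(\overline Z,WI)\otimes\Q .
\end{equation}
The sheaves $W_mI$ are successive extensions of Frobenius direct images of $I$. So $H^j_c(Z)_{<1}$ vanishes if $H^j(\overline Z,I)$ does, and in particular if $j>\dim Z$. By the localization sequence and Poincar\'e duality, it follows that for a normal variety $Z$ with function field $F$,
\begin{equation}\label{dual}
\big(H^d_c(Z)_{<1}\big)^\vee=\Big\{\Theta\in H^d(F)_{>d-1}\ :\ \begin{array}{l}\partial_u\Theta=0\text{ for all prime}\\ \text{divisors $u$ of $Z$}\end{array}\Big\}.
\end{equation}

Let $D$ be a strict normal crossings divisor on a smooth proper variety $Y$ of dimension $d$, and let $\Theta\in H^d(Y\setminus D)$. A \emph{stratum} is a component $W$ of the intersection of $s\ge1$ components of $D$. The iterated residue $\Theta_W$ lies in $H^{d-s}$ of the function field of $W$, and is defined up to sign.

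\begin{lem}\label{lem:skeleton}
A divisorial valuation $u$ has $\partial_u\Theta\ne0$ if and only if it is monomial, in local equations of $D$, at the generic point of a stratum $W$ with $\Theta_W\ne0$.
\end{lem}

\begin{proof}
Let $z$ be the centre of $u$, and let $x_1,\dots,x_s$ define the components of $D$ through $z$. If $s=0$ the residue is zero, so assume $s\ge1$. The henselization of $Y$ at $z$ is that of an affine space over $\kappa(z)$, with the $x_j$ among the coordinates. The coordinate projections split the Gysin sequences. So over the henselization $\Theta=\sum_I\{x_I\}\,\alpha_I$, where $\{x_I\}$ is the symbol of the $x_j$ with $j\in I$, and the $\alpha_I$ are regular at $z$. Thus
\[
\partial_u\Theta=\sum_I\partial_u\{x_I\}\cdot\alpha_I(z).
\]
This class of degree $d-1$ comes from the subfield of $\kappa(u)$ generated by $\kappa(z)$ and the residues of the Laurent monomials in $x$ of value $0$.

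That subfield has transcendence degree at most $(d-s)+(s-1)$. Equality holds only if $z$ is the generic point of a stratum $W$ and $u$ is monomial. In all other cases the class vanishes. In the monomial case $\kappa(u)=\kappa(z)(t_1,\dots,t_{s-1})$, and only $I=\{1,\dots,s\}$ contributes, for degree reasons. We get $\pm\{t_1,\dots,t_{s-1}\}\,\Theta_W$, which is nonzero exactly when $\Theta_W$ is.
\end{proof}

\subsection{Reduction to the top degree}
We start the proof of Theorem \ref{thm:inj}. Put $d=i$; we may assume $1\le d\le n$. Suppose that $0\ne\alpha\in H^d(X)_{<1}$ vanishes on a dense open set.

Cut $X$ successively by $n-d$ generic hypersurfaces of large degrees. Let $K$ be the field generated over $k$ by their coefficients, and let $V$ be the resulting $K$-variety, of dimension $d$. By Bertini's theorem, $\overline V=V\times_K\overline K$ is integral and normal.

Locally over $X$, each intermediate section $X'$ is a localization of an affine space over $X$, so it satisfies $S_{d+1}$. If $\dim X'>d$, then $H^d(X',\sO(-m))=0$ for $m\gg0$. By \eqref{bbe}, restriction to the next section is injective on $H^d(\ )_{<1}$. So the image of $\alpha$ in $H^d(\overline V)_{<1}$ is nonzero, and it vanishes on a dense open set.

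Choose a linear form $\Theta$ on $H^d(\overline V)_{<1}$ with $\Theta(\alpha)\ne0$, and view it as a class on the function field by \eqref{dual}. By \cite{dJ} there are a smooth projective alteration $\rho:Y\to\overline V$ and a strict normal crossings divisor $D$ such that $\Theta'=\rho^*\Theta$ is defined on $Y\setminus D$. The class $\rho^*\alpha$ vanishes on a dense open set and has slopes $<1$. So it is zero, by Berthelot's lemma \cite[Lemma 2.1]{Es}. If $\Theta'$ had no residue along $D$, then \eqref{dual} would give $0=\Theta'(\rho^*\alpha)=\deg(\rho)\,\Theta(\alpha)$. Hence $\Theta'$ has a nonzero residue.

Put $F=K(V)$, a finitely generated field over $k$. Let $\Sigma$ be the nonempty set of restrictions to $F$ of the divisorial valuations at which $\Theta'$ has a nonzero residue, taken with all positive rational scalings. Its elements are divisorial and trivial on $K$. By Lemma \ref{lem:skeleton} they have finitely many centres on $V$. These have codimension $\ge2$, because $\Theta$ has no residue along the prime divisors of $\overline V$. Choose such a centre $\xi$ which is not a specialization of another one, and put $R=\sO_{V,\xi}$.

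The image of $\xi$ in $X$ has codimension $\le d$, so it has a klt neighbourhood $(X_0,\Delta)$. The ring $R$ is a localization of $\sO_{X_0}[t]$ for some variables $t$. Let $\omega$ be the product of a local generator of $\sO(r(K_{X_0}+\Delta))$ with $(dt)^r$. Let $\omega_R$ be the module of top forms on $F/k$ which are regular in codimension $1$ on $\Spec R$. It is stable under $C$, and $\Delta\ge0$ gives
\begin{equation}\label{eff}
\eta_1\cdots\eta_r\in R\,\omega\quad\text{for }\eta_1,\dots,\eta_r\in\omega_R .
\end{equation}
Moreover $A_\omega(u)>0$ for every divisorial $u$ centred at $\xi$. This follows from \eqref{restr} if $u$ is nontrivial on $k(X)$. Otherwise $R$ is regular and $\omega$ generates $\omega_R^r$, and it is clear.

\subsection{A maximum on the skeleton}
Let $W$ be a stratum of codimension $s$ with $\Theta'_W\ne0$ whose generic point maps to $\xi$. For $m\in\R_{\ge0}^s$, let $w_m$ be the restriction to $F$ of the monomial valuation at $W$ with weights $m$. The strata containing $W$ also have nonzero iterated residue. By the choice of $\xi$, all $w_m$ with $m\neq0$ are therefore centred at $\xi$. The nonzero rational points of these finitely many cones give exactly the elements of $\Sigma$ centred at $\xi$.

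We claim that $m\mapsto A_\omega(w_m)$ is rational piecewise linear. Each function $A_\omega(w_m,y)$ is, so it is enough to show that finitely many $y$ compute the supremum.

Every total order on the group $\Z^s$ making the basis vectors positive defines a monomial valuation at $W$ with values in $\Z^s$. Its restriction to $F$ is an Abhyankar valuation over $k$ of rational rank $s$. By Knaf and Kuhlmann \cite[Theorem 1.1]{KK}, it is centred at a point $z$ of codimension $s$ on a smooth model of $F$, with regular parameters $y_1,\dots,y_s$ whose values are independent. Complete them by units to local coordinates $y$.

The centre $z$ and the values of the $y_j$ are determined by the leading terms of finitely many functions and by the signs of their exponents. So they stay the same for all nearby orders. The space of orders is compact, so finitely many such $y$ suffice for all orders. If the coordinates of $m$ are $\Q$-linearly independent, $m$ defines an order. Then $w_m$ is monomial in one of these systems, which computes $A_\omega(w_m)$. Such $m$ are dense and every $A_\omega(w_m,y')$ is continuous in $m$, so the claim follows.

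Subdivide the cones into rational cones on which $A_\omega$ is linear, and let $u_1,\dots,u_l\in\Sigma$ correspond to the edges. Since $\dim R\ge2$, we can choose $f_j,g_j$ in the maximal ideal of $R$ such that $f_j/g_j$ has $u_j$-value $0$ and residue transcendental over $\kappa(\xi)$. Put
\[
\fa=\prod_j(f_j,g_j),\qquad a=\max_j\frac{A_\omega(u_j)}{u_j(\fa)}\in\Q_{>0}.
\]
The function $m\mapsto w_m(\fa)$ is concave. Hence
\begin{equation}\label{max}
A_\omega(w)\le a\,w(\fa)\quad\text{for all $w\in\Sigma$ centred at $\xi$}.
\end{equation}
Let $u$ be one of the $u_j$ for which equality holds, normalized to have value group $\Z$, and let $\kappa$ be its residue field. There are $f,g\in\fa$ with $u(f)=u(g)=u(\fa)$ such that the residue of $f/g$ is transcendental over $\kappa(\xi)$. Replacing $\omega$ by a power, we assume $ra\in\Z$. After blowing up strata, we may also assume that $u$ is induced by a component $E'$ of $D$ with $\Theta'_{E'}\ne0$.

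\subsection{A differential form on the residue field}
Call a divisorial valuation of $\kappa/K$ \emph{polar} if it extends to a valuation of $\overline K(E')$ at which $\Theta'_{E'}$ has a nonzero residue. Let $E$ be a normal projective model of $\kappa$ over $K$, and let $D_E$ be the sum of its polar prime divisors.

The class $\Theta'_{E'}$ is, up to a nonzero factor, the pull-back of the residue of $\Theta$ at the valuation $\bar u$ which $E'$ induces on $\overline K(\overline V)$. The field $\kappa(\bar u)$ is purely inseparable over the compositum $\kappa\overline K$. Since $E$ is normal, the normalization of $E$ in $\kappa(\bar u)$ is universally homeomorphic to a connected component of $E_{\overline K}$. So \eqref{dual} gives
\[
H^{d-1}_c\big((E\setminus D_E)_{\overline K}\big)_{<1}\ne0 .
\]
By \eqref{bbe} and flat base change, $H^{d-1}(E,\sO(-D_E))\ne0$. By duality, $H^0(E,\omega_E(D_E))\ne0$.

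Here $E$ is the generic fibre of a morphism of $k$-varieties. So, after fixing a top form on $K/k$, we may identify $\omega_E$ with the sheaf of top forms on $\kappa/k$ which are regular in codimension $1$ on $E$. The finite-dimensional $K$-vector spaces $H^0(E,\omega_E(D_E))$ decrease when $E$ is blown up. They therefore have a common element $\theta\ne0$.

For every divisorial valuation $\zeta$ of $\kappa/K$ we thus have $A_\theta(\zeta)\ge0$, with equality only if $\zeta$ is polar. By Lemma \ref{lem:approx}(i), $A_\theta(\zeta)\ge0$ for all valuations $\zeta$ of $\kappa/K$.

\subsection{End of the proof}
Let $\pi$ be a uniformizer of $u$. For $h\in F^\times$ define the initial form $\ini(h)=\overline{h\pi^{-u(h)}}\,t^{u(h)}\in\kappa(t)$, with $t$ a new variable. If $z$ lifts a coordinate system $\bar z$ of $\kappa/k$, then $y=(z,\pi)$ is a coordinate system of $F$. Put
\[
\ini(h\dlog y)=\ini(h)\,\dlog\bar z\wedge\dlog t,
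\]
and similarly for $r$-canonical forms. This does not depend on $z$, and $\bar\omega=\ini(\omega)$ has degree $rA_\omega(u)$ in $t$. The initial forms of the monomials $y^I$, $I\in[0,q-1]^{\dim}$, are linearly independent over $\kappa(t)^q$. Hence, for every top form $\eta$, the form $C^e(\ini\eta)$ is either $0$ or $\ini(C^e\eta)$.

Let $S\subset\kappa[t]$ be spanned by the initial forms of the elements of $R$. It contains $\kappa(\xi)$ and has fraction field $\kappa(t)$. Take $0\ne\eta\in\omega_R$. By \eqref{eff} and the last remark, $S$, $\ini(\eta)$ and $\bar\omega$ satisfy \eqref{stable}. The element
\[
x=\ini(f)^{ra}\,(\theta\wedge\dlog t)^r/\bar\omega
\]
has degree $0$, so it lies in $\kappa$. Exchanging $f$ and $g$ if necessary, we may assume that $x$ is transcendental over $\kappa(\xi)$. This is where we use $a>0$.

Choose a divisorial valuation $\zeta_0$ of $\kappa/\kappa(\xi)$ with $\zeta_0(x)<0$. Take a normal projective birational model of $\Spec R$ on which $u$ is a prime divisor, and let $O$ be its local ring at the centre of $\zeta_0$ on that divisor. There is $b\in O$ with $u(b)=0$ which vanishes to high order on the other components of the divisor of $\pi$. Then $h(b/\pi)^{u(h)}\in O$ for all $0\neq h\in R$. It follows that the Gauss extension $\nu_0$ of $\zeta_0$ with $\nu_0(t)=\zeta_0(\bar b)$ is $\ge0$ on $S$.

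Let $\nu$ be given by Lemma \ref{lem:cartier}, and put $\zeta=\nu|_\kappa$. This valuation is trivial on $\kappa(\xi)\supset K$, and $\zeta(x)<0$. By \eqref{restr},
\[
A_{\bar\omega}(\nu)\ \ge\ A_\theta(\zeta)+a\,\nu(\ini f)-\tfrac1r\,\zeta(x)\ >\ A_\theta(\zeta)\ \ge\ 0 .
\]
So the positive values of $\nu$ are bounded away from $0$, and all exceed $A_\theta(\zeta)$. Hence $\zeta$ is discrete, and $A_\theta(\zeta)=A_\theta(\zeta,\bar z)=0$ for some $\bar z$. By Lemma \ref{lem:approx}(ii), $\zeta$ is divisorial. It is therefore polar.

Let $\zeta'$ be an extension of $\zeta$ at which $\Theta'_{E'}$ has a nonzero residue. By Lemma \ref{lem:skeleton}, applied to $E'$, it is monomial at a stratum $W\subsetneq E'$ with $\Theta'_W\ne0$. The generic point of $W$ maps to $\xi$, because $\zeta$ is trivial on $\kappa(\xi)$. For rational $\epsilon>0$, consider the monomial valuation at $W$ with weight $1$ on $E'$ and $\epsilon$ times the weights of $\zeta'$ on the other components. Its restriction $w$ to $F$ lies in $\Sigma$ and is centred at $\xi$.

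Let $y=(z,\pi)$ with $z$ lifting $\bar z$, and put $h=f^{ra}(\dlog y)^r/\omega$. Then $u(h)=0$, and the residue $x\,(\dlog\bar z/\theta)^r$ of $h$ has $\zeta$-value $\zeta(x)<0$. So $w(h)<0$ for small $\epsilon$. This says
\[
A_\omega(w)\ge A_\omega(w,y)>a\,w(f)\ge a\,w(\fa),
\]
which contradicts \eqref{max}. Theorems \ref{thm:inj} and \ref{thm:chow} are proved.\qed

\section{Proof of Theorem \ref{thm:fano}}

By Lemma \ref{lem:approx}(i), a valuation with $A_{X,\Delta}<0$ has its centre outside every open set on which the pair is lc. By \eqref{restr}, the hypothesis of the theorem is then preserved by extension of the perfect ground field. The group $CH_0\otimes\Q$ injects under field extensions. So we may assume that $k$ is algebraically closed and uncountable, and we must show that $CH_0(X)\otimes\Q=\Q$.

\begin{prop}\label{prop:horizontal}
Let $(X,\Delta)$ be any projective pair with $-(K_X+\Delta)$ ample. Let $\psi:X^\circ\to Z^\circ$ be a proper surjective morphism from a dense open subset of $X$, with $K=k(Z^\circ)$ algebraically closed in $F=k(X)$. If $Z^\circ$ has positive dimension and is not uniruled, there is a valuation $w$ of $F/K$ with $A_{X,\Delta}(w)<0$.
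\end{prop}

We first deduce the theorem. Call a subset of $X$ \emph{constant} if all its closed points have the same class in $CH_0(X)\otimes\Q$. Choose a dominant rational map $X\dashrightarrow Z$ with irreducible constant general fibres and with $\dim Z$ minimal. By flattening, we may represent it by a flat projective morphism $\widetilde X\to Z$, with $Z$ normal and projective and $\widetilde X\to X$ birational. All its fibres have constant image in $X$. Indeed, each component of $\widetilde X\times_Z\widetilde X$ dominates $Z$, and a point of a variety is rationally equivalent to a cycle on any dense open subset.

Given a morphism $\P^1\to Z$, choose a curve in $\widetilde X\times_Z\P^1$ which is finite over $\P^1$. Its fibres are rationally equivalent, so the image of $\widetilde X\times_Z\P^1$ in $X$ is constant. If $Z$ were uniruled, composing with its maximal rationally chain connected fibration \cite[IV.5.2]{Ko} would contradict minimality. So the base of any such minimal map is not uniruled.

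Now take the quotient of $X$ by chains of fibres of $\widetilde X\to Z$ \cite[IV.4.16]{Ko}. It is proper on a dense open set, its fibres are constant, and its base has dimension $\le\dim Z$. After Stein factorization, we may thus assume that our minimal map is proper on a dense open set. If $\dim Z>0$, the centre of the valuation in Proposition \ref{prop:horizontal} dominates $Z$. This is impossible, as the pair is lc outside a finite set. So $Z$ is a point and $X$ is constant.

It remains to prove Proposition \ref{prop:horizontal}.

\subsection{Slopes on the base}
Put $d=\dim Z^\circ$, and let $\sL=\sO(-r(K_X+\Delta))$ be an ample line bundle. By flattening, choose a normal projective model $Z$ of $K$ such that no prime divisor of $X$ is mapped into a subset of codimension $\ge2$. Let $\psi:U\to Z$ be the map on its domain of definition. Its generic fibre $X_K$ is projective. For a Weil divisor $D$ on $Z$ put
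\[
\deg D=\psi^*D\cdot\sL^{n-1}.
\]
This is zero on principal divisors, nonnegative on effective ones, and positive on ample ones. Extend it to the normal finite purely inseparable covers $Z'\to Z$ so that pull-back preserves degrees. We call these simply \emph{covers}.

A general complete intersection curve of $X$ lifts, after composition with a power of Frobenius, to a nonconstant curve in the smooth locus of $Z'$. Such curves pass through general points of $Z'$, which is not uniruled. So the theorem of Miyaoka and Mori \cite{MM} gives
\begin{equation}\label{mm}
\deg K_{Z'}\ge0\quad\text{for every cover } Z'.
\end{equation}

Let $\Fr$ denote the absolute Frobenius. Slopes of a coherent sheaf $\sE$ will be those of its torsion-free quotient, and they will always be the strong ones. That is, we take the Harder--Narasimhan filtration of the generic fibre over the perfect closure of $K$. It comes from a filtration of $\Fr^{e*}\sE$ for some $e$, whose slopes we divide by $p^e$. Then
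\begin{gather*}
\mu_{\min}(\sE\otimes\sE')\ge\mu_{\min}(\sE)+\mu_{\min}(\sE'),\\
\mu_{\max}(\mathcal{H}om(\sE,\sE'))\le\mu_{\max}(\sE')-\mu_{\min}(\sE).
\end{gather*}
This is the theorem of Ramanan and Ramanathan \cite{RR}. For degree functions like ours, which give a nonnegative weight to each prime divisor, see \cite[Appendix A]{CM} and \cite[\S\S2--3]{JLR}. A lower bound for $\mu_{\min}$ passes to extensions and to targets of generically surjective maps.

\begin{lem}\label{lem:cover}
For every $\epsilon>0$ there is a cover $Z'\to Z$ with $\mu_{\min}(\Omega^1_{Z'})\ge-\epsilon$ and $\mu_{\min}(\Omega^1_{Z'/Z})\ge0$.
\end{lem}

\begin{proof}
Let $Z'$ be a cover with the second property, such as $Z$ itself, and suppose that the first fails. Then the tangent sheaf $T$ of $Z'$ has a slope $>\epsilon$. By \eqref{mm} it also has a slope $\le-\epsilon/d$. Among the $d$ numbers $\delta=(\epsilon/d)(2p)^{-j}$, $1\le j\le d$, choose one such that no slope of $T$ lies in $]-2p\delta,-\delta]$. Let $\sG$ be the step of the Harder--Narasimhan filtration with slopes $>-\delta$. The quotient by $\sG$ is nonzero and has slopes $\le-2p\delta$.

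We construct a $p$-closed foliation $\sF\ne T$ with $\mu_{\max}(T/\sF)\le-\delta$. If $\sG$ is defined on $Z'$, take $\sF=\sG$. The bracket $\wedge^2\sG\to T/\sG$ and the $p$-th power map $\Fr^*\sG\to T/\sG$ vanish by comparison of slopes.

Otherwise we argue as in \cite{JLR}. Let $e\ge1$ be minimal such that $\sG$ is given by a saturated subsheaf $\sG_e\subset\Fr^{e*}T$. By Cartier descent, the canonical connection does not preserve $\sG_e$. Let $\sF$ be the kernel of the resulting nonzero map
\[
T\to\mathcal{H}om(\sG_e,\Fr^{e*}T/\sG_e).
\]
It is a $p$-closed foliation, since the connection has zero curvature and zero $p$-curvature. The target has slopes $\le p^e(\delta-2p\delta)\le-\delta$, as required.

Let $g:Z''\to Z'$ be the cover whose function field consists of the $p$-th roots of the constants of $\sF$. In codimension $1$ we have (\cite{Ek}, see also \cite[\S2.4]{JLR})
\[
\Fr^*\Omega^1_{Z''/Z'}\cong g^*(T/\sF)^\vee,\qquad \deg K_{Z''}=\deg K_{Z'}+\big(1-\tfrac1p\big)\deg(T/\sF).
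\]
The sheaf $\Omega^1_{Z''/Z}$ is an extension of $\Omega^1_{Z''/Z'}$ by a quotient of $g^*\Omega^1_{Z'/Z}$. So $Z''$ again has the second property. The canonical degree has dropped by at least $(\epsilon/2d)(2p)^{-d}$. By \eqref{mm}, this can happen only finitely often.
\end{proof}

\begin{lem}\label{lem:theta}
For every coherent sheaf $\sE$ on $Z$ and every $q=p^e$,
\[
\mu_{\min}\big(\Fr^e_*(\omega_Z\otimes\sE)\big)\ge\mu_{\min}(\sE)/q .
\]
\end{lem}

\begin{proof}
We work in codimension $1$ and take $\sE$ torsion-free. Let $\pi:Z'\to Z$ be as in Lemma \ref{lem:cover}. Put $h=\Fr^e\circ\pi$ and $\sV=\omega_{Z'}\otimes\pi^*\sE$. By \eqref{mm}, $\mu_{\min}(\sV)\ge\mu_{\min}(\sE)$. The trace of $\pi$ gives a generically surjective map $h_*\sV\to\Fr^e_*(\omega_Z\otimes\sE)$.

Let $I$ be the nilpotent ideal of the diagonal in the fibre product of $h$ with itself. The sheaf $h^*h_*\sV$ is filtered with quotients $\sV\otimes I^j/I^{j+1}$, and $\bigoplus I^j/I^{j+1}$ is a quotient of the symmetric algebra of $\Omega^1_{Z'}$. In this quotient $(df)^q=0$ for every local function $f$ on $Z$. So the $q$-th power map factors through $\Fr^{e*}\Omega^1_{Z'/Z}$. It follows that each $I^j/I^{j+1}$ is a quotient of a sum of sheaves
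\[
\big(\Fr^{e*}\Omega^1_{Z'/Z}\big)^{\otimes b}\otimes\big(\Omega^1_{Z'}\big)^{\otimes c},\qquad c\le d(q-1).
\]
Hence $\mu_{\min}(h^*h_*\sV)\ge\mu_{\min}(\sE)-\epsilon dq$. Since $h^*$ multiplies slopes by $q$, the lemma follows on letting $\epsilon\to0$.
\end{proof}

\subsection{The filtered section ring}
Put $\sR_m=\psi_*(\sL^m|_U)$ for $m\ge0$. These sheaves are quasi-coherent and torsion-free.

\begin{lem}\label{lem:growth}
There is a constant $M$ such that $\mu_{\min}(\sE)\le Mm$ for every nonzero coherent subsheaf $\sE\subset\sR_m$.
\end{lem}

\begin{proof}
The normal $K$-algebra $R=\bigoplus H^0(X_K,\sL^m)$ is finite over a graded polynomial ring $K[x]=K[x_0,\dots,x_{n-d}]$. Embed it in a graded free module $\bigoplus_jK[x]e_j$. For a prime divisor $D\subset Z$ with local ring $\sO_D$ and uniformizer $\pi_D$, let $B_D$ be the integral closure of $\sO_D[x]$ in $R$. It is finite over $\sO_D[x]$, so it lies in $\pi_D^{-c_D}\bigoplus_j\sO_D[x]e_j$ for some $c_D$. For almost all $D$ we can take $c_D=0$, and $B_D$ is the stalk of $\bigoplus\sR_m$.

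Let $D$ be one of the remaining divisors, with $\deg D>0$. Some prime divisor of $X$ lies over $D$; let $v$ be the order of vanishing along it. Let $f\in B_D$ have degree $m$ and not be divisible by $\pi_D$. Then $v'(f)<v'(\pi_D)$ for one of the finitely many components $v'$ of the divisor of $\pi_D$ on $\Spec B_D$.

Adding a large multiple of the grading to $v$ and to the $v'$ gives divisorial valuations centred at the closed vertex of $\Spec B_D$. The local ring there is normal and excellent. By the Izumi--Rees theorem \cite{Re}, these valuations are bounded by constant multiples of one another. So $v(f)\le c(m+1)$ for a constant $c$. Thus the stalk of $\sR_m$ at $D$ lies in $\pi_D^{-c(m+1)}B_D$.

Consequently there is a divisor $G$, independent of $m$, such that $\sR_m$ embeds in a direct sum of copies of $\sO((m+1)G)$ at all prime divisors of positive degree. So $\mu_{\min}(\sE)\le(m+1)\deg G$. Apply this to the image of $\sE^{\otimes N}$ in $\sR_{mN}$ and let $N\to\infty$.
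\end{proof}

Let $H$ be an ample divisor on $Z$. Choose $m_1\ge1$ such that the reflexive sheaf $\sL^{m_1}(-\psi^*H)$ on $X$ is globally generated, and put
\[
\delta=\frac{\deg H}{rm_1+1}.
\]
Fix a rational $n$-form $\eta_0\neq0$. Trivializing $\sL$ generically by $\eta_0^{-r}$, we view sections of $\sL^m$ as elements of $F$, and sections of $\omega_X\otimes\sL^m$ as forms.

For $t\in\Z$, let $S_{m,t}\subset F$ be the union of the generic fibres of the coherent subsheaves $\sE\subset\sR_m$ with $\mu_{\min}(\sE)\ge t\delta$. With new variables $s$ and $\tau$,
\[
S=\bigoplus_{m\ge0,\ t\in\Z}S_{m,t}\,s^m\tau^{-t}
\]
is a ring. It contains $K$ and $\tau$, and its fraction field is $F(s,\tau)$. Choose a nonzero section $\eta_1$ of $\omega_X\otimes\sL^{m_0}$ with $m_0\ge1$, and an integer $t_0\le-\deg K_Z/\delta$. Put
\begin{gather*}
\eta=s^{m_0}\tau^{-t_0}\,\eta_1\wedge\dlog s\wedge\dlog\tau,\\
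\omega=s\,(\eta_0\wedge\dlog s\wedge\dlog\tau)^r .
\end{gather*}

We check \eqref{stable}. Let $f\in S_{m,t}$ lie in the generic fibre of $\sE\subset\sR_m$, where $\mu_{\min}(\sE)\ge t\delta$. The form $C^e(fs^m\tau^{-t}\eta)$ is zero unless $m+m_0=qm'$ and $t+t_0=qt'$ for integers $m'\ge1$ and $t'$. In that case it equals
\[
s^{m'}\tau^{-t'}\,C^e(f\eta_1)\wedge\dlog s\wedge\dlog\tau .
\]
The form $C^e(f\eta_1)$ lies in the generic fibre of the image of the map
\[
\Fr^e_*\sE\to\psi_*\big((\omega_X\otimes\sL^{m'})|_U\big)
\]
given by multiplication by $\eta_1$ followed by $C^e$. Lemma \ref{lem:theta}, applied to $\sE\otimes\omega_Z^{-1}$, shows that this image has $\mu_{\min}\ge t'\delta$. Since $\Delta\ge0$, the sheaf $\omega_X^{\otimes r}$ maps to $\sL^{-1}$. So a product of any $r$ forms of this kind lies in $S\omega$. Decomposing an arbitrary element of $S$ into homogeneous parts, we obtain \eqref{stable}.

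By Lemma \ref{lem:growth}, the Gauss valuation $\nu_0$ which is trivial on $F$ and has $\nu_0(\tau)=1$, $\nu_0(s)=M/\delta$ is $\ge0$ on $S$. Lemma \ref{lem:cartier}, with $x=1/\tau$, gives a valuation $\nu\ge0$ on $S$ such that
\[
\nu(\tau)>0,\qquad A_\omega(\nu)\le\nu(\tau).
\]
Its restriction $w$ to $F$ is trivial on $K$, so it has a centre $z$ on $X_K$. Let $g\in F$ represent a generator of $\sL$ at $z$. Then $\eta_0^r/g$ generates $\sO(r(K_X+\Delta))$ at $z$, and \eqref{restr} gives
\[
A_\omega(\nu)\ge A_{X,\Delta}(w)+\tfrac1r\,\nu(gs).
\]
Each global section of $\sL^{m_1}(-\psi^*H)$ defines a map $\sO_Z(H)\to\sR_{m_1}$. Hence some $f\in S_{m_1,\,rm_1+1}$ generates $\sL^{m_1}$ at $z$, and
\[
m_1\,\nu(gs)=\nu(fs^{m_1})\ge(rm_1+1)\,\nu(\tau).
\]
The last three displays give $A_{X,\Delta}(w)\le-\nu(\tau)/rm_1<0$. This proves Proposition \ref{prop:horizontal} and Theorem \ref{thm:fano}.\qed

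\section{Comments}\label{sec:comments}

Corollary \ref{cor:point} fails for lc singularities, even for isolated complete intersection singularities. Over $\F_5$, consider the threefold $X\subset\P^5$ defined by
\[
x_0^4+x_1^4+x_2^4+x_3^4=0,\qquad y^2-2z^2=x_0^2+x_1^2+x_2^2+x_3^2 .
\]
It is smooth outside the two conjugate points where $x=0$. At these it is \'etale locally the cone over the Fermat quartic surface, so it is lc. Each point of that surface gives a conic on $X$ through both singular points, and these conics cover $X$. Thus \eqref{chow} holds. But the first equation has no nonzero solution in $\F_5$, and $2$ is not a square, so $X(\F_5)$ is empty. By Theorem \ref{thm:chow}, the failure comes entirely from $H^3$.

The statement one would like is Corollary \ref{cor:point}, and with it Corollary \ref{cor:fano}, for all klt varieties. This note falls short of it, since klt singularities need not be Cohen--Macaulay in characteristic $p$ \cite{To}. Depth enters at one place only: it makes restriction to a generic complete intersection of dimension $i$ injective on $H^i(X)_{<1}$. Theorem \ref{thm:chow} therefore holds for every klt variety with this weak Lefschetz property. Proving that property in general is what remains to be done. Theorem \ref{thm:fano} has no depth hypothesis, so together with \cite{BE} it also gives the congruence for lc Fano varieties with Witt-rational singularities.

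Finally, Theorem \ref{thm:fano} concerns rational equivalence of $0$-cycles. The proof does not show that $X$ is rationally chain connected, because a rational curve on the base is lifted only to a multisection.

\begin{thebibliography}{GNT}

\bibitem[Ba]{Ba} J. Baudin, \emph{A Grauert--Riemenschneider vanishing theorem for Witt canonical sheaves}, arXiv:2506.14647.

\bibitem[Bg]{Bg} G. Bergman, \emph{A weak Nullstellensatz for valuations}, Proc. Amer. Math. Soc. 28 (1971).

\bibitem[BBE]{BBE} P. Berthelot, S. Bloch, H. Esnault, \emph{On Witt vector cohomology for singular varieties}, Compos. Math. 143 (2007).

\bibitem[BG]{BG} R. Bieri, J. Groves, \emph{The geometry of the set of characters induced by valuations}, J. Reine Angew. Math. 347 (1984).

\bibitem[BE]{BE} M. Blickle, H. Esnault, \emph{Rational singularities and rational points}, Pure Appl. Math. Q. 4 (2008).

\bibitem[Bl]{Bl} S. Bloch, \emph{Lectures on algebraic cycles}, Duke Univ. Math. Ser. IV, 1980.

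\bibitem[BEL]{BEL} S. Bloch, H. Esnault, M. Levine, \emph{Decomposition of the diagonal and eigenvalues of Frobenius for Fano hypersurfaces}, Amer. J. Math. 127 (2005).

\bibitem[Ca]{Ca} E. Canton, \emph{Berkovich log discrepancies in positive characteristic}, Pure Appl. Math. Q. 16 (2020).

\bibitem[CM]{CM} H. Chen, A. Moriwaki, \emph{Positivity in Arakelov geometry over adelic curves}, Progr. Math. 355, Birkh\"auser, 2024.

\bibitem[CD]{CD} D.-C. Cisinski, F. D\'eglise, \emph{Mixed Weil cohomologies}, Adv. Math. 230 (2012).

\bibitem[De]{De} F. D\'eglise, \emph{Motifs g\'en\'eriques}, Rend. Semin. Mat. Univ. Padova 119 (2008).

\bibitem[dJ]{dJ} A. J. de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES 83 (1996).

\bibitem[Ek]{Ek} T. Ekedahl, \emph{Foliations and inseparable morphisms}, Proc. Sympos. Pure Math. 46, Part 2, 1987.

\bibitem[Es]{Es} H. Esnault, \emph{Varieties over a finite field with trivial Chow group of 0-cycles have a rational point}, Invent. Math. 151 (2003), 187--191.

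\bibitem[ELS]{ELS} J.-Y. \'Etesse, B. Le Stum, \emph{Fonctions $L$ associ\'ees aux $F$-isocristaux surconvergents I}, Math. Ann. 296 (1993).

\bibitem[Fu]{Fu} O. Fujino, \emph{Cone theorem and Mori hyperbolicity}, J. Differential Geom. 129 (2025).

\bibitem[GNT]{GNT} Y. Gongyo, Y. Nakamura, H. Tanaka, \emph{Rational points on log Fano threefolds over a finite field}, J. Eur. Math. Soc. 21 (2019).

\bibitem[HM]{HM} C. Hacon, J. McKernan, \emph{On Shokurov's rational connectedness conjecture}, Duke Math. J. 138 (2007).

\bibitem[HW1]{HW3} C. Hacon, J. Witaszek, \emph{On the relative minimal model program for threefolds in low characteristics}, Peking Math. J. 5 (2022).

\bibitem[HW2]{HW4} C. Hacon, J. Witaszek, \emph{On the relative minimal model program for fourfolds in positive and mixed characteristic}, Forum Math. Pi 11 (2023).

\bibitem[JLR]{JLR} E. Jovinelly, B. Lehmann, E. Riedl, \emph{Globally $F$-regular varieties are rationally chain connected}, arXiv:2611.25068.

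\bibitem[KK]{KK} H. Knaf, F.-V. Kuhlmann, \emph{Abhyankar places admit local uniformization in any characteristic}, Ann. Sci. \'Ec. Norm. Sup\'er. 38 (2005).

\bibitem[Ko]{Ko} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[MM]{MM} Y. Miyaoka, S. Mori, \emph{A numerical criterion for uniruledness}, Ann. of Math. 124 (1986).

\bibitem[MN]{MN} M. Musta\c{t}\u{a}, J. Nicaise, \emph{Weight functions on non-archimedean analytic spaces and the Kontsevich--Soibelman skeleton}, Algebr. Geom. 2 (2015).

\bibitem[Pe]{Pe} D. Petrequin, \emph{Classes de Chern et classes de cycles en cohomologie rigide}, Bull. Soc. Math. France 131 (2003).

\bibitem[RR]{RR} S. Ramanan, A. Ramanathan, \emph{Some remarks on the instability flag}, T\^ohoku Math. J. 36 (1984).

\bibitem[Re]{Re} D. Rees, \emph{Izumi's theorem}, in: Commutative algebra (Berkeley, 1987), Springer, 1989.

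\bibitem[Ro]{Ro} M. Rost, \emph{Chow groups with coefficients}, Doc. Math. 1 (1996).

\bibitem[Te]{Te} M. Temkin, \emph{Metrization of differential pluriforms on Berkovich analytic spaces}, in: Nonarchimedean and tropical geometry, Springer, 2016.

\bibitem[To]{To} B. Totaro, \emph{The failure of Kodaira vanishing for Fano varieties, and terminal singularities that are not Cohen--Macaulay}, J. Algebraic Geom. 28 (2019).

\bibitem[XZ]{XZ} C. Xu, Z. Zhuang, \emph{On positivity of the CM line bundle on K-moduli spaces}, Ann. of Math. 192 (2020).

\bibitem[Zh]{Zh} Q. Zhang, \emph{Rational connectedness of log $\Q$-Fano varieties}, J. Reine Angew. Math. 590 (2006).

\end{thebibliography}

\end{document}
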